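\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Abar}{\overline{\mathcal{A}}}
\newcommand{\mc}{\mathcal}
\newcommand{\chh}{\widehat{\mathrm{ch}}_2}
\newcommand{\degh}{\widehat{\deg}\,}
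\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{Geometric local systems and roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an algebraic extension of $\Q$. Consider the local systems of a given rank on a smooth complex variety which have traces in $F$ and appear in the first cohomology of an abelian scheme. We show that these are finite in number, for every variety and every rank, if and only if $[F(\zeta_m):F]\to\infty$. This extends Faltings' finiteness theorem to abelian schemes of unbounded dimension, and shows that the roots of unity in the infinite family of Lam--Litt are unavoidable. The proof bounds the height of a Picard--Fuchs equation by arithmetic Riemann--Roch, and then uses $p$-curvature to prove a Northcott theorem with no bound on the degree.
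\end{abstract}

\maketitle

\section{Introduction}

Faltings \cite{Fal83} proved that abelian schemes of a given dimension over a fixed complex curve have only finitely many monodromy representations. Deligne \cite{Del87} extended this to all $\Q$-local systems of geometric origin of a given rank. Both theorems concern the rank over $\Q$, so they apply to complex local systems only when the degree of the coefficient field is bounded. Lam and Litt \cite{LL23} asked whether that bound can be removed, and showed that it cannot: the projective line minus four points carries infinitely many rank two local systems of geometric origin with the same local monodromy. Their examples come from torsion points on an elliptic curve, and have trace fields $\Q(\zeta_m+\zeta_m^{-1})$.

The goal of this paper is to show that, for local systems coming from abelian schemes, roots of unity are the \emph{only} reason for finiteness to fail. This holds in every rank and on every smooth variety, proper or not.

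\subsection{Main results}
Let $X$ be a smooth connected complex variety. We say that a $\C$-local system $\V$ on $X$ \emph{comes from an abelian scheme} if there are a dense open $U\subset X$ and an abelian scheme $\pi:A\to U$, of any dimension, such that $\V|_U$ is a subquotient of $R^1\pi_*\C$. Such a $\V$ is semisimple, and the traces of its monodromy generate a number field $K_\V$, the \emph{trace field}. We always count local systems up to isomorphism.

\begin{question}
Over which coefficient fields $F\subset\Qbar$, of possibly infinite degree, does the finiteness theorem of Faltings and Deligne remain true?
\end{question}

Our first result is a complete answer for abelian schemes.

\begin{theorem}\label{thm:field}
Let $F\subset\Qbar$ be a field. The following are equivalent.
\begin{enumerate}
\item For every smooth connected complex variety $X$ and every $n$, only finitely many local systems of rank $n$ on $X$ come from abelian schemes and have traces in $F$.
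\item $[F(\zeta_m):F]\to\infty$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

\begin{example}
Condition (2) holds whenever $F\cap\Q^{\rm ab}$ is a number field. It therefore holds for the compositum of all Galois extensions of $\Q$ with non-abelian simple Galois group. It also holds for the real field $\Q(2^{1/d}:d\geq1)$, which embeds in no finite extension of any $\Q_p$.
\end{example}

In fact there is no need to fix $F$.

\begin{definition}
The \emph{cyclotomic level} $m(\V)$ is the largest integer $m$ such that $[K_\V(\zeta_m):K_\V]\leq\rk\V$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth connected complex variety, and let $n,m\geq1$. Only finitely many local systems $\V$ of rank $n$ on $X$ come from abelian schemes and satisfy $m(\V)\leq m$.
\end{theorem}

\begin{corollary}\label{cor:abelian}
Fix $X$, $n$ and $b$.
\begin{enumerate}
\item Only finitely many local systems $\V$ of rank $n$ on $X$ come from abelian schemes and satisfy $[K_\V\cap\Q^{\rm ab}:\Q]\leq b$. In particular, only finitely many have a trace field whose Galois closure has group $S_d$ or $A_d$, where $d=[K_\V:\Q]$.
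\item Let $\pi:A\to X$ range over the abelian schemes which admit a field $E\subset\End(A)\otimes\Q$ with $2\dim(A/X)\leq n[E:\Q]$ and $[E\cap\Q^{\rm ab}:\Q]\leq b$. Then the irreducible constituents of the local systems $R^1\pi_*\C$ form a finite set.
\end{enumerate}
\end{corollary}

\begin{remark}[Comparison with earlier work]
\begin{enumerate}
\item Litt \cite{Lit21} proved finiteness when $F$ embeds in a finite extension of $\Q_p$. Such a field satisfies condition (2) of Theorem~\ref{thm:field}, so for abelian schemes we recover his result, by a different method. His theorem applies to all local systems of geometric origin, and ours does not; see \S\ref{sec:loose}.
\item Lam \cite{Lam22} proved finiteness in rank two, with no condition on the trace field, for curves of genus two and for four-punctured spheres with unipotent local monodromy. He was motivated by an analogue of Maeda's conjecture, which suggests that trace fields over finite fields are typically as far from abelian as possible. Corollary~\ref{cor:abelian} shows that the opposite happens on a fixed complex variety.
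\end{enumerate}
\end{remark}

\subsection{Differential equations of bounded height}
After some reductions, $X$ is a curve over $\Qbar$. The idea is to count the Picard--Fuchs equations rather than their monodromy representations. The proof has three parts.

The first (\S\ref{sec:northcott}) is a Northcott theorem. Differential equations of bounded height whose $p$-curvatures are nilpotent outside a \emph{fixed} finite set of primes have only finitely many monodromy representations, whatever their fields of definition. The mechanism is the divergence of $\sum\log p/p$, as in Bombieri--Zannier \cite{BZ01}, and we exploit it by the $p$-adic determinant method of Heath-Brown \cite{HB02}.

The second (\S\ref{sec:wild}) is where roots of unity enter. If $\V$ is wildly ramified along the fiber of $X$ at $p$, then $K_\V$ nearly contains $\zeta_p$. So a bound on $m(\V)$ confines the bad primes to a fixed set. This is analogous to Beckmann's theorem \cite{Bec89} on finite covers.

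The third (\S\S\ref{sec:chern}--\ref{sec:height}) bounds the height of a Picard--Fuchs equation for some Galois conjugate of $\V$, independently of the dimension of the abelian scheme. It rests on the proportionality of the second arithmetic Chern character of the Hodge bundle to its degree. Formulas of this kind are due to K\"ohler and Maillot--R\"ossler for abelian schemes, and to Bost and K\"uhn for modular curves; see \cite{Koh05,MR02,Kuh01}. We prove the weak semi-abelian version that we need.

\section{Preliminaries on abelian schemes}

\subsection{Reductions}
For an embedding $\sigma:K_\V\to\C$ we write $\V^\sigma$ for the corresponding Galois conjugate of $\V$.

\begin{lemma}\label{lem:basic}
Suppose $\V$ comes from an abelian scheme.
\begin{enumerate}
\item If $\mathbb W$ is an irreducible constituent of the pullback of $\V$ to a connected finite \'etale cover, then $m(\mathbb W)\leq m(\V)$.
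\item If $\V$ is irreducible, there are a principally polarized abelian scheme $\pi:A\to X$, an integer $\mu\geq 1$, and an embedding $K_\V\subset\End(A)\otimes\Q$, such that the $\sigma$-eigenspace of $R^1\pi_*\C$ is $(\V^\sigma)^{\oplus\mu}$ for every $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The conjugates of $\mathbb W$ over $K_\V$ are also constituents, so $[K_{\mathbb W}K_\V:K_\V]\rk\mathbb W\leq\rk\V$. Hence $[K_{\mathbb W}(\zeta):K_{\mathbb W}]\leq\rk\mathbb W$ implies $[K_\V(\zeta):K_\V]\leq\rk\V$.

(2) Start with any abelian scheme over $U$ in which $\V$ appears. The $\Q$-isotypic component containing $\V$ is a sub-variation of Hodge structure \cite{Del87}. Its monodromy factors through $\pi_1(X)$, so it extends to $X$ and comes from an abelian scheme $A_1$ there \cite[4.4.3]{Del71}. By Zarhin's trick, $A=(A_1\times A_1^\vee)^4$ is principally polarized. The center of the endomorphism algebra of the local system $R^1\pi_*\Q$ is $K_\V$. The Deligne torus is connected and acts on this field by automorphisms, hence trivially. So $K_\V$ acts by Hodge endomorphisms.
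\end{proof}

\begin{lemma}\label{lem:spec}
Let $X$ be a smooth complex curve. There are a curve $X_0$ over $\Qbar$ and an isomorphism $\pi_1(X)\simeq\pi_1(X_0(\C))$ under which every irreducible local system coming from an abelian scheme corresponds to another such. On $X_0$, the data of Lemma~\ref{lem:basic}(2) may be chosen over $\Qbar$.
\end{lemma}

\begin{proof}
Spread $X$ out to a family of pointed curves over a smooth $\Qbar$-variety $B$. Fix $b_0\in B(\Qbar)$, with fiber $X_0$, and a path to $b_0$ from the point corresponding to $X$. An abelian scheme on $X$ spreads out over a variety dominating $B$. Taking a multisection, we get an abelian scheme over a connected finite \'etale cover of a dense open $B^\circ\subset B$. Since $\pi_1(B^\circ)\to\pi_1(B)$ is onto, every parallel transport of the original local system to a point of $B^\circ$ occurs in this family.

Now degenerate to $b_0$ along a punctured disc in $B^\circ$. By Schmid \cite{Sch73}, the transported local system on $X_0$ has a filtration whose graded pieces are polarizable $\Z$-variations of weights $0,1,2$. The middle piece comes from an abelian scheme. The outer pieces have finite monodromy, so they do too, after tensoring with $H^1$ of a constant elliptic curve.

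For the last claim, spread the data out over the product of $X_0$ with a connected $\Qbar$-variety, and specialize to a $\Qbar$-point.
\end{proof}

Fix a hyperbolic curve $X=\Xbar\setminus D$ over $\Qbar\subset\C$, and integers $n\geq2$ and $m\geq1$. We say that $\V$ satisfies $(\star)$ if it is irreducible of rank $n$, comes from an abelian scheme, has trivial determinant and unipotent local monodromy along $D$, and has $m(\V)\leq m$.

\begin{proposition}\label{prop:reduce}
To prove Theorem~\ref{thm:main} it suffices to show, for all such $X,n,m$, that only finitely many $\V$ satisfy $(\star)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic} we may consider only irreducible local systems. By the Lefschetz theorem and Lemma~\ref{lem:spec} we may assume that $X$ is a curve over $\Qbar$.

The determinant of $\V$ has finite order \cite[Lemma 4.2.1]{LL23}, and takes values in $K_\V$. The eigenvalues of local monodromy are roots of unity of degree at most $n$ over $K_\V$. So all these roots of unity have order at most $m$. This settles $n=1$, and hence the case where $X$ is not hyperbolic.

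Otherwise there is a finite \'etale cover of $X$, depending only on $m$, on which every $\V$ has trivial determinant and unipotent local monodromy. Pullback to this cover is finite-to-one on irreducible local systems. By Lemma~\ref{lem:basic}(1), the pullback either satisfies $(\star)$ or is a sum of local systems of smaller rank and level at most $m$. We conclude by induction on $n$.
\end{proof}

\subsection{Toroidal compactifications}\label{sec:FC}
We recall what we need from \cite[IV.5--6, V.5, VI.1, VI.4]{FC90}; see also \cite{Lan12}. For each $g$, fix a smooth projective admissible cone decomposition. It gives a smooth proper stack $\Abar_g$ over $\Z$, whose boundary is a normal crossings divisor with components $D_\rho$. For $N\in\{3,5\}$, the level $N$ version $\Abar_{g,N}$ is a smooth projective scheme over $\Z[\zeta_N,1/N]$ with geometrically connected fibers.

The universal abelian scheme extends to a semi-abelian scheme, with Hodge bundle $\omega$. Its first de Rham cohomology extends to a vector bundle $\mc H$ with logarithmic connection, and there is an exact sequence
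\begin{equation}\label{eq:hodge}
0\to\omega\to\mc H\to\omega^\vee\to0.
\end{equation}
In characteristic zero $\mc H$ is Deligne's canonical extension. In characteristic $p$, any two values of the $p$-curvature of $\mc H$ compose to zero. This holds on the interior by \cite[Theorem 5.10]{Kat70}, and hence everywhere.

\section{A Northcott theorem}\label{sec:northcott}

\subsection{Scalar equations}\label{sec:scalar}
Fix a number field $k$ over which $\Xbar$, $D$, a point $x_0\in X$ and a non-constant rational function $z$ are defined. Put $\partial=d/dz$, and fix an integer $a\geq1$. Let $S$ be a finite set of primes such that $\Xbar$ has a smooth model over $\mc O_k[1/S]$, on every fiber of which $z$ is a separating function. For a place $v$ of $\Qbar$ above $p\notin S$, the generic point of the fiber defines the Gauss norm $|\cdot|_v$ on $\Qbar(X)$.

In this section a \emph{connection} is an irreducible logarithmic connection $V$ of rank $n$ on $(\Xbar,D)$ over $\Qbar$, with nilpotent residues and trivial determinant. We write $\nabla$ for $\nabla_\partial$, and $\tau$ for a flat generator of $\det V$. Given a non-zero $s\in H^0(\Xbar,V(ax_0))$, define rational functions $w_0,\dots,w_n$ by
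\[
w_i\,\tau=s\wedge\dots\wedge\widehat{\nabla^is}\wedge\dots\wedge\nabla^ns.
\]
Their poles are bounded independently of $(V,s)$, so they lie in $W\otimes\Qbar$ for a fixed finite-dimensional space $W\subset k(X)$. By irreducibility $w_n\neq0$, and
\begin{equation}\label{eq:ode}
\nabla^ns=\sum_{i<n}\pm\frac{w_i}{w_n}\nabla^is.
\end{equation}
So the point $w=[w_0:\dots:w_n]\in\mathbb P(W^{n+1})$ determines $V$. Fix a basis of $W$, and enlarge $S$ so that it is orthonormal for all the Gauss norms. The \emph{height} of $(V,s)$ is the absolute logarithmic Weil height of $w$.

\begin{definition}
Let $v$ lie above $p\notin S$. We say that $V$ is \emph{nilpotent at $v$} if, over some number field, there is a $\nabla$-stable lattice $\Lambda$ over the valuation ring of $|\cdot|_v$ with $\nabla^{np}\Lambda\subset p\Lambda$.
\end{definition}

\begin{lemma}\label{lem:cyclic}
Let $O$ be a discrete valuation ring, with a derivation that kills a uniformizer $\varpi$. Suppose that a differential module of rank $n$ over its fraction field has a $\nabla$-stable lattice, and let $s$ be a cyclic vector. Then $s,\dots,\nabla^{n-1}s$ span a $\nabla$-stable lattice.
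\end{lemma}

\begin{proof}
The module $\Lambda=\sum_{j\geq0}O\nabla^js$ is bounded, so it is a lattice. In $\Lambda/\varpi$, once some $\nabla^js$ lies in the span of its predecessors, so do all later ones. Hence the first $n$ span $\Lambda/\varpi$, and Nakayama's lemma applies.
\end{proof}

Let $G_j$ be the matrix whose columns express $\nabla^j$ of the basis $s,\dots,\nabla^{n-1}s$ in that basis. The recursion $G_{j+1}=\partial G_j+G_1G_j$ shows that $w_n^jG_j$ is homogeneous of degree $j$ in $w$. Let $c_1,\dots,c_n$ be the coefficients of the characteristic polynomial of $G_p$. Then $Q_{p,i}=w_n^{ip}c_i$ is a form of degree $ip$ on $W^{n+1}$, whose coefficients are elements of $k(X)$ of Gauss norm at most $1$.

\begin{lemma}\label{lem:small}
Suppose $V$ is nilpotent at $v$, and scale $w$ so that $\max_i|w_i|_v=1$. Then $|Q_{p,i}(w)|_v\leq|p|^{1/n}$ for all $i$.
\end{lemma}

\begin{proof}
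Work over a large number field, with valuation ring $O$ at the Gauss norm and constant uniformizer $\varpi$. The derivation $\partial^p$ of $O/p$ vanishes. So for any stable lattice $\Lambda$, the operator $\nabla^p$ is linear on $\Lambda/p$.

Its characteristic polynomial, with coefficients in $O/p$, does not depend on $\Lambda$. Indeed, two stable lattices have bases of the form $(e_i)$ and $(\varpi^{n_i}e_i)$, and the matrices of $\nabla^p$ in these bases are conjugate. For the lattice in the definition, the $n$-th power of the matrix is divisible by $p$. So its eigenvalues have absolute value at most $|p|^{1/n}$, and the same bound holds for the non-leading coefficients of its characteristic polynomial. By Lemma~\ref{lem:cyclic} we may compare with the lattice spanned by $s,\dots,\nabla^{n-1}s$, and we get $|c_i|_v\leq|p|^{1/n}$.
\end{proof}

\subsection{Finiteness}

\begin{theorem}\label{thm:northcott}
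Fix $B$. Only finitely many connections $V$ are nilpotent at every place outside $S$ and admit a section $s$ for which $(V,s)$ has height at most $B$.
\end{theorem}

\begin{proof}
Let $\Sigma\subset\mathbb P(W^{n+1})(\Qbar)$ be the set of points so obtained, and suppose that they represent infinitely many connections. Choose a closed subvariety $Z$, minimal such that $Z\cap\Sigma$ represents infinitely many connections. Then $Z$ is irreducible of positive dimension, and for every dense open $Z^\circ\subset Z$ the set $Z^\circ\cap\Sigma$ represents infinitely many connections. Let $k_1\supset k$ be a number field of definition for $Z$.

\emph{Step 1: for almost all primes $\mathfrak p$ of $k_1$, some $Q_{p,i}$ does not vanish identically on $Z$ modulo $\mathfrak p$.}
Our connections form a bounded family \cite{Nit93}. So the pairs $(V,s)$ all occur in an algebraic family of logarithmic connections with cyclic section, over a base of finite type. Some irreducible subvariety of this base dominates $Z$, and it contains two points with distinct irreducible monodromy. Join them by an irreducible curve, and let $C$ be its normalization. Then for some loop $\gamma$, the trace of monodromy along $\gamma$ is a non-constant holomorphic function on $C(\C)$. It is therefore unbounded near some point $t_0$ of the smooth compactification of $C$.

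We claim that some $w_i/w_n$ has a pole along $\Xbar\times\{t_0\}$. If not, the coefficients of \eqref{eq:ode} are holomorphic near $(x,t_0)$ for all but finitely many $x$. Representing $\gamma$ by a loop that avoids these points, we find that the trace is bounded near $t_0$, a contradiction.

The pole persists modulo almost every prime. If the $p$-curvature over $\overline{\mathbb F}_p(X\times C)$ were nilpotent, the elements $\nabla^js$ with $j<np$ would span a stable lattice over the local ring of $\Xbar\times\{t_0\}$. This contradicts Lemma~\ref{lem:cyclic}, and proves Step 1.

\emph{Step 2: auxiliary forms.}
Let $R=\bigoplus R_T$ be the homogeneous coordinate ring of the closure of $Z$ over $\mc O_{k_1}$, and let $r(T)$ be the rank of $R_T$. Enlarge $S$ so that for $\mathfrak p$ outside $S$, Step 1 holds and $R/\mathfrak p$ is a domain. Expand the coefficients of the form from Step 1 in a system of functions that is orthonormal for the Gauss norm at $\mathfrak p$. One of the resulting components is a form $\psi$ with $\mathfrak p$-integral constant coefficients, of degree $e\leq np$, which is non-zero in $R/\mathfrak p$. By Lemma~\ref{lem:small},
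\[
|\psi(w)|_v\leq|p|^{1/n}\|w\|_v^e\qquad\text{for all }w\in\Sigma\text{ and }v\mid\mathfrak p.
\]

\emph{Step 3: the determinant.}
Let $T$ be large and put $r=r(T)$. Choose monomials $f_1,\dots,f_r$ forming a basis of $R_T\otimes\Q$. Since $\Sigma\cap Z$ is dense in $Z$, it contains points $P_1,\dots,P_r$ with $\Delta=\det(f_i(P_j))\neq0$. At every place $|\Delta|_v\leq\prod_j\|P_j\|_v^T$, with an extra factor $r!$ if $v$ is archimedean.

Now let $v\mid\mathfrak p\mid p$, with $p\notin S$ and $p\leq T/4n$. Since $R/\mathfrak p$ is a domain, the submodules $\psi^jR_{T-je}$ of $R_T$ are nested direct summands locally at $\mathfrak p$. Computing in a basis adapted to them improves the bound at $v$ by the factor $|p|^{\kappa}$, where
\[
\kappa=\frac1n\sum_{j\geq1}r(T-je)\geq\frac1n\Big\lfloor\frac{T}{2np}\Big\rfloor\, r(\lceil T/2\rceil)\geq\frac{cTr}{p}.
\]
Here $c>0$ is independent of $T$ and $p$. The product formula gives
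\[
0\leq\log r!+rTB-c\,rT\sum_{p\leq T/4n,\ p\notin S}\frac{\log p}{p}.
\]
Since $\log r!=O(r\log T)$ and the sum diverges, this is false for large $T$.
\end{proof}

\section{Reduction modulo $p$}\label{sec:wild}

Let $\V$ satisfy $(\star)$. Put $K=K_\V$, and let $A$ be the abelian scheme over $\Qbar$ given by Lemmas~\ref{lem:basic} and~\ref{lem:spec}. Let $H$ be the canonical extension to $\Xbar$ of its first de Rham cohomology.

\subsection{Wild inertia}
Let $\xi$ be a valuation of $\Qbar(X)$ which extends a $p$-adic valuation of $\Qbar$, and whose residue field is transcendental over $\overline{\mathbb F}_p$. Choose $\ell\in\{3,5\}$ different from $p$.

\begin{lemma}\label{lem:inertia}
The inertia group $P$ at $\xi$ of the extension $\Qbar(X)(A[\ell])/\Qbar(X)$ is a $p$-group of order at most $m^{n^3}$. It is trivial if $p>m$.
\end{lemma}

\begin{proof}
The value group of $\xi$ is divisible, so the absolute inertia group is pro-$p$. The kernel of $\GL(T_\ell A)\to\GL(A[\ell])$ is pro-$\ell$. So the image of inertia in $\GL(T_\ell A)$ is isomorphic to $P$.

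Let $\gamma\in P$ and $\alpha\in\End(A)$. We claim that $\tr(\gamma\alpha\mid T_\ell A)\in\Q$; this is the argument of \cite[IX, \S4]{SGA7}. Descend everything to a number field $k'$, so that $\xi$ becomes discrete. Over $k'(X)(A[\ell])$, both $A$ and $A^\vee$ have semi-abelian reduction. Let $G$ and $G'$ be the identity components of the special fibers. Since $\gamma$ acts trivially on the residue field, it induces automorphisms of $G$ and $G'$. The Tate module is an extension of $M\otimes\Z_\ell$ by $T_\ell G$, where $M$ is the character group of the toric part of $G'$, and this is compatible with $\gamma$ and $\alpha$. Endomorphisms of $G$ and of $M$ have integer traces, which proves the claim.

By non-degeneracy of the trace form of $K$, the $K\otimes\Q_\ell$-linear trace of every power of $\gamma$ lies in $K$. So the characteristic polynomial of $\gamma$ over $K\otimes\Q_\ell$ lies in $K[T]$. It has at most $n$ distinct roots, because each eigenspace of $K$ is a sum of copies of one representation of dimension $n$. Each root $\zeta$ therefore satisfies $[K(\zeta):K]\leq n$, and so has order at most $m$. Hence $P$ has exponent at most $m$.

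Finally, if $\gamma$ is trivial on one eigenspace of $K$, then its characteristic polynomial is a power of $T-1$, and $\gamma=1$. So $P$ embeds in $\GL_n(\overline{\Q}_\ell)$, and Burnside's bound on linear groups of finite exponent gives $|P|\leq m^{n^3}$.
\end{proof}

The next lemma is a variant of a result of Dwork--Robba and L\"utkebohmert \cite{Lut93}. The degree of our cover is unbounded, and only its inertia is controlled.

\begin{lemma}\label{lem:disc}
Let $t\in\Qbar(X)$ identify a closed disc in $X^{\rm an}_{\C_p}$ with the closed unit disc. There is $r>0$, depending only on $p,m,n$, such that $A[\ell]$ is constant over $\{|t|\leq r\}$.
\end{lemma}

\begin{proof}
Let $Y$ be the finite \'etale Galois cover of the disc that trivializes $A[\ell]$, and let $\xi$ be the Gauss point of the disc. The derivation $d/dt$ has norm $1$ on the completed residue field at $\xi$, and on its unramified extensions. This field is stable \cite[5.3.2]{BGR84}. So by Lemma~\ref{lem:inertia}, the field at a point of $Y$ above $\xi$ is obtained from an unramified extension by at most $b=n^3\log_2m$ further steps, each of degree $p$ and with residue degree $p$.

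Consider one step. Let $y$ lift a generator of the residue extension, and let $f$ be its minimal polynomial. Then $1,y,\dots,y^{p-1}$ is an orthonormal basis, so $|f'(y)|\geq|p|$. Differentiating $f(y)=0$ shows that the norm of $d/dt$ grows by a factor at most $|p|^{-1}$.

The supremum norm on $Y$ is attained above $\xi$. Hence $d/dt$ has norm at most $|p|^{-b}$ on $\mc O(Y)$. Taylor expansion at a point above $t=0$ therefore converges for $|t|\leq|p|^{b+2}$. It defines a section of $Y$ over this smaller disc.
\end{proof}

\subsection{A model independent of $\V$}\label{sec:model}
Enlarge $k$ so that $\Xbar$ has a regular semistable model $\mc X_1$ over $\mc O_k$, smooth outside $S$. Enlarge $S$ to contain all primes $p\leq m$, and at least one prime. At each place $v$ of $k$ above $S$, repeatedly blow up the point where the section $x_0$ meets the fiber. The successive exceptional curves correspond to smaller and smaller closed discs about $x_0$. We stop once the disc is small enough for Lemma~\ref{lem:disc}, and continue to call the model $\mc X_1$.

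Now contract all components of fibers that do not meet $x_0$ \cite[6.7, Theorem 1]{BLR90}. We obtain a normal model $\mc Y$ with geometrically integral fibers. It is smooth outside one point $y_v$ for each $v$ above $S$, and it depends only on $(X,n,m)$ and our fixed choices. For a finite extension $k'/k$, the base change $\mc Y_{k'}$ to $\mc O_{k'}$ is again normal. We write $\xi_v$ for the generic point of its fiber at a finite place $v$ of $k'$, and $O_v$ for the local ring at $\xi_v$.

\begin{proposition}\label{prop:lattice}
If $k'$ is large enough, depending on $A$, then the generic fiber of $H$ contains an $O_v$-lattice $\Lambda_v$ for every finite place $v$ of $k'$, with the following properties.
\begin{enumerate}
\item For any extension of discrete valuation rings $O_v\subset O'$ such that $A$ extends to a map $\Spec O'\to\Abar_g$, the pullback of $\mc H$ is $\Lambda_v\otimes O'$.
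\item $\Lambda_v$ is stable under all derivations of $O_v$ over $\mc O_{k'}$.
\item If $v$ lies above $p\notin S$, then $\nabla^{2p}\Lambda_v\subset p\Lambda_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
For almost all $v$, the abelian scheme extends over $\xi_v$. For the others, Lemmas~\ref{lem:inertia} and~\ref{lem:disc} show that $A[\ell]$ is unramified at $\xi_v$ after a finite extension of $k'$. So in all cases $A$ defines a map from the strict henselization of $O_v$ to the proper scheme $\Abar_{g,\ell}$. The pullback of $\mc H$ is Galois invariant, and it descends to a lattice $\Lambda_v$ satisfying (1).

Local equations of the boundary pull back to constants times units, so their logarithmic derivatives are integral. This gives (2). Formation of the $p$-curvature commutes with pullback of logarithmic connections, here to the ring $O_v/p$. So (3) follows from \S\ref{sec:FC}.
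\end{proof}

\section{Computing the second Chern character}\label{sec:chern}

\subsection{Arithmetic Chern numbers}
In this section $A$ is any principally polarized abelian scheme of relative dimension $g$, with unipotent local monodromy, over any smooth curve $X$ over $\Qbar$. Choose a connected cover of $\Xbar$, of degree $e$, over which $A$ has full level $15$ structure. Choose a regular projective model $\mc X'$ of this cover over a ring of integers $\mc O_{k'}$, which maps to $\Abar_g$, and to $\Abar_{g,N}$ over $\Z[1/N]$ for $N=3,5$. For a hermitian vector bundle $\mc F$ on $\mc X'$ put
\[
\Phi(\mc F)=\frac{\degh\chh(\mc F)}{e\,[k':\Q]}.
\]
This number is unchanged by further covers, modifications and extensions of $k'$.

The Hodge metric on $\omega$ is singular along the boundary, so we use the arithmetic Chow groups of Burgos Gil--Kramer--K\"uhn \cite{BKK05}. They prove that this metric is log-singular, and that log-singular bundles have functorial arithmetic Chern classes. They also prove that the complex of log-log forms, used to define these groups, computes the usual Deligne cohomology of the compactification. Put $\Phi(A)=\Phi(\omega)$. It is additive under products and vanishes for constant $A$. Degrees of bundles and divisors on the generic fiber of $\mc X'$ are also divided by $e$.

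\begin{proposition}\label{prop:ch2}
There is an absolute constant $c$ such that $\Phi(A)=c\deg\omega$ for all $X$ and $A$.
\end{proposition}

\begin{proof}
\emph{Step 1: a formula with boundary terms.}
Fix a large $g$ and $N\in\{3,5\}$. Esnault and Viehweg \cite[Theorem 1.1]{EV02} show that $\mathrm{ch}_2(\mc H)=2\,\mathrm{ch}_2(\omega)$ vanishes in the rational Chow group of the generic fiber of $\Abar_{g,N}$. The Chern form $\mathrm{ch}_2(\omega)$ vanishes identically on Siegel space, by Hirzebruch proportionality. Hence, with rational coefficients,
\[
\chh(\omega)=(Z,0)+\mathrm a(\eta),
\]
where $Z$ is a combination of divisors in finitely many closed fibers, and $\eta$ is a closed smooth $(1,1)$-form. By averaging we may assume that $Z$ and $\eta$ are invariant under $\mathrm{Sp}_{2g}(\Z/N)$.

By Borel \cite{Bor74}, the second rational cohomology of the interior is spanned by $c_1(\omega)$. So the invariant part of $H^2(\Abar_{g,N}(\C),\Q)$ is spanned by $c_1(\omega)$ and the $D_\rho$. By smooth proper base change the same is true in the $\ell$-adic cohomology of each geometric fiber. Thus $\eta$, and the part of $Z$ in each fiber, are numerically equivalent to combinations of these classes.

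Pull back to $\mc X'[1/N]$, where arithmetic degrees are defined modulo $\Q\log N$. We obtain real numbers $c_N$ and $b_\rho$, depending only on $g$ and $N$, such that for every $A$ of dimension $g$,
\begin{equation}\label{eq:boundary}
\Phi(A)\equiv c_N\deg\omega+b(A)\pmod{\Q\log N},\qquad b(A)=\sum_\rho b_\rho\deg D_\rho.
\end{equation}

\emph{Step 2: removing the boundary terms.}
At a cusp with local monodromy $T$, consider the semi-definite form $Q(x,y)=\langle x,(T-1)y\rangle$ on $H_1$ modulo the vanishing cycles. The local intersection numbers with the $D_\rho$ are read off from the coordinates of $Q$ in a smooth cone containing it. So $b(A)$ is a sum over the cusps of a $\GL_g(\Z)$-invariant function of $Q$, homogeneous of degree one.

Suppose $A=A_1\times B_1\times B_2$, with $B_1,B_2$ constant and $\dim B_1=\dim A_1$. Let $\ell\in\{7,11\}$. Pass to a cover over which $A_1[\ell]$ is constant; this multiplies $\Phi$, $\deg\omega$ and $b$ by its degree. As in \cite{FK91}, divide $A_1\times B_1$ by the graph of an anti-symplectic isomorphism $A_1[\ell]\simeq B_1[\ell]$. Let $A'$ be the product of the quotient with $B_2$. It is principally polarized.

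The homology lattice of the quotient projects onto $\ell^{-1}H_1(A_1,\Z)$, and its pairing is $\ell\langle\ ,\ \rangle$. So at each cusp $Q$ is replaced by a form equivalent to $Q/\ell$, and $b(A')=b(A)/\ell$. On the other hand, the isogeny identifies the Hodge bundles over $\Z[1/\ell]$, and rescales the metric on one summand by a power of $\ell$. So $\deg\omega$ is unchanged, and $\Phi(A')-\Phi(A)\in\Q\log\ell$. By \eqref{eq:boundary}, $b(A)\in\Q\log\ell+\Q\log N$. Using both values of $\ell$ gives $b(A)\in\Q\log N$.

\emph{Step 3.}
Fix an elliptic family $A_0$ with $\deg\omega>0$, and define $c$ by $\Phi(A_0)=c\deg\omega$. Given $A$, multiply $A$ and $A_0$ by constant factors so that both have the form considered in Step 2, with the same large $g$. Degrees are rational. So Step 2 gives $c\equiv c_N$, and then $\Phi(A)\equiv c\deg\omega$, modulo $\Q\log N$. Finally $\Q\log3\cap\Q\log5=0$.
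\end{proof}

\section{Bounding the height}\label{sec:height}

We return to the setting of \S\ref{sec:wild}. From now on $C$ and $O(\cdot)$ denote bounds which do not depend on $\V$, $A$ or $k'$, unless we say otherwise. Enlarge $k'$ so that $H$ has a filtration by subconnections whose graded pieces $V_1,\dots,V_{2g/n}$ are absolutely irreducible. Each $V_j$ is the connection attached to some $\V^\sigma$. We choose $\mc X'$ so that it dominates $\mc Y_{k'}$.

\subsection{The infinite places}\label{sec:arch}
Fix a complex place of $k'$. Let $h$ be the Hodge metric on $H|_X$, and $\theta$ the Higgs field. By the Ahlfors--Schwarz lemma, the operator norm of $\theta$ with respect to the Poincar\'e metric is bounded by an absolute constant. In particular
\begin{equation}\label{eq:arakelov}
\int_X|\theta|^2=O(g),\qquad\deg\omega=O(g).
\end{equation}
The variation is a sum of irreducible variations tensored with constant Hodge structures. So flat subbundles have flat orthogonal complements, and $(H,h)$ is the orthogonal flat direct sum of the $V_j$. On each $V_j$, the metric is a harmonic map with bounded gradient. In a flat frame that is orthonormal at a base point, its derivatives of each order are therefore uniformly bounded on compact sets, and so is the monodromy of any fixed loop.

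Near a cusp with coordinate $q$, use a canonical frame of $H$, in which the connection is $d+N\,dq/q$ with $N$ constant and nilpotent. Let $h_\epsilon$ be the smooth metric on $H$ which equals $h$ for $|q|\geq2\epsilon$, equals the constant matrix $h(\epsilon)$ for $|q|\leq\epsilon$, and is interpolated in between by a fixed cut-off function of $|q|/\epsilon$. It respects the decomposition into the $V_j$.

Fix a small $\epsilon_0$. By the bounds above, the hermitian holomorphic bundles $(V_j,h_{\epsilon_0})$ lie in a family which is compact in the $C^\infty$ topology, and which depends only on $X$ and $n$. Fix a K\"ahler metric on $\Xbar$ and a positive metric on $\mc O(x_0)$. We now choose the integer $a$ of \S\ref{sec:scalar} so large that $H^1(V(ax_0))=0$ for every $V$ in this compact family. The analytic torsion of $V(ax_0)$ is then continuous on the family, and hence bounded.

\begin{lemma}\label{lem:arch}
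We have $\Phi(\mc H,h_{\epsilon_0})\geq-Cg$.
\end{lemma}

\begin{proof}
Let $\epsilon<\epsilon_0/2$. As a function of the metric, $\Phi$ is a negative multiple of Donaldson's functional, up to a constant. So it is concave along geodesics \cite{Don85}. Hence $\Phi(\mc H,h_\epsilon)-\Phi(\mc H,h_{\epsilon_0})$ is at most a constant times the average over complex places of
\[
\int_{\Xbar}\big|\tr\big(F_{h_{\epsilon_0}}\log(h_{\epsilon_0}^{-1}h_\epsilon)\big)\big|,
\]
where $F$ denotes curvature. The integrand is supported on the annuli $\epsilon_0\leq|q|\leq2\epsilon_0$, where it is $O(g)$.

It remains to bound $\Phi(\mc H,h_\epsilon)$ from below for some small $\epsilon$, which may depend on $A$. Give $\omega$ and $\mc H/\omega$ the induced metrics. By the Bott--Chern formula for \eqref{eq:hodge}, the difference between $\Phi(\mc H,h_\epsilon)$ and $\Phi(\omega,h_\epsilon)+\Phi(\mc H/\omega,h_\epsilon)$ is a constant times the average of $\int|\beta_\epsilon|^2$. Here $\beta_\epsilon$ is the second fundamental form. In the next paragraph we let $\epsilon\to0$, and the implied constants may depend on $A$.

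Put $y=\log(1/|q|)$. In the canonical frame $h^{-1}\partial h=N\,dq/q-2\theta$, which has Hodge norm $O(1/(|q|y))$ \cite{Sch73}. So on the annulus $\epsilon\leq|q|\leq2\epsilon$, the metrics $h$ and $h_\epsilon$ agree up to a relative error $O(1/y)$, together with two derivatives in $\log q$. On $|q|\leq\epsilon$ the metric $h_\epsilon$ is constant, with eigenvalues bounded above and below by powers of $\log(1/\epsilon)$, and $\omega$ is a holomorphic subbundle. Elsewhere $|\beta_\epsilon|=|\theta|$. It follows that $\int|\beta_\epsilon|^2\to\int|\theta|^2$. In a holomorphic frame of $\omega$, the metric $h$ is the imaginary part of the period matrix, so it has the form $yQ$ plus a harmonic matrix. Along the linear path from $h_\epsilon$ to $h$, the Bott--Chern integral is then bounded by a multiple of
\[
y_0^{-2}+\int_0^\infty\frac{u\,du}{(y_0+u)^3}=O(1/y_0),\qquad y_0=\log(1/\epsilon).
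\]
So $\Phi(\omega,h_\epsilon)\to\Phi(A)$. The same argument applies to the dual of $\mc H/\omega$, whose metric differs from that of $\omega$ by an absolute constant factor.

We conclude that $\lim\Phi(\mc H,h_\epsilon)=2\Phi(A)+O(\deg\omega)+O(\int|\theta|^2)$, now with absolute constants. This is $O(g)$ by Proposition~\ref{prop:ch2} and \eqref{eq:arakelov}.
\end{proof}

From now on all metrics are induced by $h_{\epsilon_0}$. Saturate the filtration of $H$ in the bundle $\mc H$ on $\mc X'$, and let $\mc V_j$ be the reflexive hulls of the graded pieces. They are vector bundles, since $\mc X'$ is a regular surface. The filtration splits orthogonally at the infinite places, and passing to the reflexive hull can only increase $\mathrm{ch}_2$. So $\Phi(\mc H)\leq\sum_j\Phi(\mc V_j)$. By Lemma~\ref{lem:arch} there is an index $j$ such that, for $V=V_j$ and $\mc V=\mc V_j$,
\begin{equation}\label{eq:piece}
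\Phi(\mc V)\geq-C.
\end{equation}

\subsection{The finite places}
Let $\mc E$ be the reflexive sheaf on $\mc Y_{k'}$ whose generic fiber is $V$, and whose stalk at $\xi_v$ is the subquotient lattice induced by $\Lambda_v$. The fibers of $\mc Y_{k'}$ are integral, so $\det\mc E$ is the pullback of a fractional ideal. Twisting by a hermitian line bundle on $\Spec\mc O_{k'}$ does not change $\Phi(\mc V)$, because $\deg V=0$. So after enlarging $k'$ and twisting both $\mc E$ and $\mc V$, we may assume that $\tau$ generates $\det\mc E$ and has Hodge norm $1$ at every complex place.

Let $I$ be the image of $\bigwedge^n\mc E\to\det\mc E=\mc O$. This ideal is cosupported at the singular points of $\mc Y_{k'}$.

\begin{lemma}\label{lem:colength}
We have $\log\#(\mc O/I)\leq C[k':\Q]$.
\end{lemma}

\begin{proof}
Let $R$ be the completed local ring of $\mc Y$ at $y_v$, and $\varpi$ a uniformizer of $k_v$. Choose a function $t$, regular and vanishing at $y_v$, whose restriction to the special fiber has non-zero differential. Then $R$ is finite over $R_0=\mc O_{k_v}[[t]]$. The Noether different $\mathfrak N_t$ consists of the elements $\delta=\sum a_ib_i$, where $\sum a_i\otimes b_i\in R\otimes_{R_0}R$ is killed by all $x\otimes1-1\otimes x$. It cuts out the ramification locus. Away from the closed point, this locus is a finite set of horizontal curves. Choose $u$ with $du\neq0$ at their generic points, and put $t'=t+\varpi u$. Then $\mathfrak N_t+\mathfrak N_{t'}$ has finite colength in $R$.

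Let $R'$ and $R_0'$ be the base changes to a completion of $k'$, and let $M$ be the completed stalk of $\mc E$. It is reflexive, hence free over the regular ring $R_0'$. For $\delta\in\mathfrak N_t$, multiplication by $\delta$ on $M$ factors through the free $R'$-module $L=R'\otimes_{R_0'}M$, by $x\mapsto\sum a_i\otimes b_ix$. The induced map $\bigwedge^nM\to\bigwedge^nL$ extends to the reflexive hull $\det M$. So multiplication by $\delta^n$ on $\det M$ factors through $\bigwedge^nM$, and $\delta^n\in I$. The same holds for $t'$. Hence $I$ contains the base change of a fixed ideal of finite colength in $R$.
\end{proof}

The following comparison is in the spirit of Wahl's local Chern classes \cite{Wah93}. We give $H^0(\mc Y_{k'},\mc E(ax_0))$ the $L^2$ metrics.

\begin{proposition}\label{prop:RR}
We have $\degh H^0(\mc Y_{k'},\mc E(ax_0))\geq[k':\Q]\,(\Phi(\mc V)-C)$.
\end{proposition}

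\begin{proof}
Choose a resolution $\rho:\widetilde{\mc Y}\to\mc Y_{k'}$ which is an isomorphism over the smooth locus, dominates $\mc X_{1,k'}$, and makes $\widetilde{\mc E}=\rho^*\mc E/\text{torsion}$ locally free. Then $\det\widetilde{\mc E}=I\cdot\mc O=\mc O(-Z)$ for an effective exceptional divisor $Z$. We may assume that $\mc X'$ dominates $\widetilde{\mc Y}$, by a map $\pi$. Intersection numbers and lengths are weighted by the logarithms of the sizes of the residue fields. Put $d=[k':\Q]$.

\emph{Step 1: $d\,\Phi(\mc V)\leq\degh\chh(\widetilde{\mc E})-Z^2/2$.}
The bundles $\mc V$ and $\pi^*\widetilde{\mc E}$ agree, with their metrics, on the generic fiber. By Proposition~\ref{prop:lattice}(1) they also agree at every point above a $\xi_v$. So they agree outside the fibers over finitely many closed points $y\in\mc Y_{k'}$. The difference of their Chern numbers is a sum of localized Chern characters, each of which can be computed over the strict henselization at $y$.

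There $\widetilde{\mc E}$ is globally generated, and $\rho^{-1}(y)$ has dimension at most one. So $n-1$ general sections are everywhere independent. This gives a flag of subbundles of $\widetilde{\mc E}$ with graded pieces $\mc O,\dots,\mc O,\mc O(-Z_y)$, where $Z_y$ is the part of $Z$ above $y$. Saturate this flag in $\mc V$. The graded pieces have the form $\mc I_i\otimes\mc O(Z_i)$, where $Z_i$ is a divisor above $y$ and $\mc I_i$ is an ideal of finite colength. The contribution of $y$ to $\mathrm{ch}_2(\mc V)-\mathrm{ch}_2(\pi^*\widetilde{\mc E})$ is therefore
\[
\sum_i\Big(\frac{Z_i^2}{2}-\operatorname{length}(\mc O/\mc I_i)\Big)-\frac{(\pi^*Z_y)^2}{2}\leq-\deg(\pi)\frac{Z_y^2}{2},
\]
since vertical divisors have non-positive self-intersection.

\emph{Step 2: Riemann--Roch.}
Let $\mc M=\mc O(ax_0)$, let $\mc K$ be the relative dualizing sheaf of $\widetilde{\mc Y}$, and let $\widehat\chi$ denote the degree of the determinant of cohomology with its Quillen metric. By \cite{GS92},
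\[
\widehat\chi(\widetilde{\mc E}\otimes\mc M)=n\widehat\chi(\mc M)+\degh\chh(\widetilde{\mc E})+\widehat c_1(\widetilde{\mc E})\cdot\Big(\widehat c_1(\mc M)-\tfrac12\widehat c_1(\mc K)\Big).
\]
The semistable model $\mc X_{1,k'}$ has rational singularities, so $\widehat\chi(\mc M)$ can be computed on $\mc X_1$ and is $O(d)$. The function $\log\|\tau\|$ is bounded and $Z\cdot\mc M=0$, so the last term is $Z\cdot\mc K/2+O(d)$. By Step 1 and adjunction,
\[
\widehat\chi(\widetilde{\mc E}\otimes\mc M)\geq d\,\Phi(\mc V)+\frac{Z^2+Z\cdot\mc K}{2}-Cd=d\,\Phi(\mc V)-\chi(\mc O_Z)-Cd.
\]

\emph{Step 3: $\chi(\mc O_Z)\leq Cd$.}
We have $I\subset\rho_*\mc O(-Z)$, so
\[
\chi(\mc O_Z)\leq\log\#H^0(\mc O_Z)\leq\log\#(\mc O/I)+\log\#R^1\rho_*\mc O(-Z).
\]
Over a strict henselization, $\mc O(-Z)$ is generated by two general sections. So $R^1\rho_*\mc O(-Z)$ is a quotient of $(R^1\rho_*\mc O)^{\oplus2}$. The sheaf $R^1\rho_*\mc O$ is the base change of the corresponding sheaf for $\mc X_1\to\mc Y$, and so has weighted length $O(d)$. Now apply Lemma~\ref{lem:colength}.

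Finally, $H^1(\widetilde{\mc E}\otimes\mc M)$ is finite and the analytic torsion is bounded, by the choice of $a$. So $\degh H^0(\widetilde{\mc E}\otimes\mc M)\geq\widehat\chi(\widetilde{\mc E}\otimes\mc M)-Cd$. This lattice is contained in $H^0(\mc E(ax_0))$, because $\mc E$ is reflexive.
\end{proof}

\subsection{A small cyclic vector}

\begin{theorem}\label{thm:height}
There are $a$, $S$ and $B$, independent of $\V$, with the following property. If $\V$ satisfies $(\star)$, then the connection $V$ attached to some Galois conjugate of $\V$ is nilpotent at every place outside $S$, and has a section $s$ for which $(V,s)$ has height at most $B$.
\end{theorem}

\begin{proof}
Take $V$ as in \eqref{eq:piece}. Since $n\geq2$, it is nilpotent outside $S$ by Proposition~\ref{prop:lattice}(3).

By Proposition~\ref{prop:RR}, the hermitian lattice $H^0(\mc E(ax_0))$ has normalized degree at least $-C$. Its rank is a fixed positive integer. The absolute Siegel lemma \cite{RT96} gives a non-zero section $s$, defined over a finite extension $k''$ of $k'$, with
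\[
\sum_v\frac{[k''_v:\Q_v]}{[k'':\Q]}\log\|s\|_v\leq C.
\]

Let $v$ be finite. The norm of $s$ in the stalk at $\xi_v$ is at most $\|s\|_v$. By Proposition~\ref{prop:lattice}(2), the operator $\nabla$ has norm at most $1$ there if $v$ is outside $S$, and bounded norm otherwise. Since $\tau$ generates $\det\mc E$, we get $|w_i|_{\xi_v}\leq C_v\|s\|_v^n$, with $C_v=1$ outside $S$.

Let $v$ be infinite. Fix a small closed disc in $X(\C)$, away from $x_0$ and from the poles of $\partial$. The uniform bounds of \S\ref{sec:arch} and Cauchy's estimates give $\sup|w_i|\leq C\|s\|_v^n$ on this disc.

The norms $|\cdot|_{\xi_v}$ and these supremum norms are fixed norms on $W$. They agree with the coordinate norms at almost all places of $k$, and are equivalent to them at the others. Summing over $v$ bounds the height of $w$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
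By Theorems~\ref{thm:height} and~\ref{thm:northcott}, every $\V$ satisfying $(\star)$ has a Galois conjugate in a fixed finite set. Each local system in this set has finitely many conjugates. We conclude by Proposition~\ref{prop:reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
If $K_\V\subset F$, then $[K_\V(\zeta_m):K_\V]\geq[F(\zeta_m):F]$. So (2) bounds $m(\V)$ in terms of $n$, and (1) follows from Theorem~\ref{thm:main}.

Conversely, suppose $[F(\zeta_m):F]\leq e$ for infinitely many $m$. Let $X=\mathbb P^1\setminus\{0,1,\lambda,\infty\}$. Lam and Litt attach an irreducible rank two local system $\V_m$ on $X$ to a character of order $m>2$ of the fundamental group of the elliptic curve branched at these four points. The $\V_m$ are pairwise distinct, have traces in $\Q(\zeta_m)$, and appear in the first cohomology of families of curves \cite[Theorem 1.1.6, Remark 1.1.8, Proposition 4.2.2]{LL23}. The sum of the conjugates of $\V_m$ under $\mathrm{Gal}(F(\zeta_m)/F)$ comes from an abelian scheme, has traces in $F$, and has rank at most $2e$. Infinitely many of these sums are distinct, so (1) fails for some $n\leq2e$.
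\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
For any number field $K$ we have
\[
[K(\zeta_m):K]\geq\frac{\varphi(m)}{[K\cap\Q^{\rm ab}:\Q]}.
\]
So the first claim of (1) follows from Theorem~\ref{thm:main}. A field of degree $d$ with group $S_d$ or $A_d$ has no abelian subfield of degree greater than $3$, which gives the second claim. For (2), each eigenspace of $E$ on $R^1\pi_*\C$ has rank at most $n$ and has traces in a conjugate of $E$. Now apply (1).
\end{proof}

\section{Some loose ends}\label{sec:loose}

\subsection{}
We have not proved Theorem~\ref{thm:main} for arbitrary local systems of geometric origin. Theorem~\ref{thm:northcott} makes no reference to abelian schemes, but the other two parts of the proof do. The rationality of traces in Lemma~\ref{lem:inertia} uses that the trace field acts by endomorphisms. Proposition~\ref{prop:ch2} uses the Siegel modular variety; its analogue for general motives is in the spirit of the conjectures of Maillot--R\"ossler \cite{MR02}.

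\subsection{}
Our results say that along any infinite family of fixed rank, the abelian part of the trace field has degree tending to infinity. They give no rate of growth. In the examples of \cite{LL23} the whole trace field is abelian, which suggests the following analogue of Jordan's theorem on finite linear groups.

\begin{question}
Fix $X$ and $n$. Is $[K_\V:K_\V\cap\Q^{\rm ab}]$ bounded, as $\V$ ranges over the local systems of geometric origin of rank $n$ on $X$?
\end{question}

\end{document}
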